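\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\up}{\operatorname{up}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Slow movement and localisation on boundedly many sites\\ for the biased random walk on critical percolation clusters\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the random walk with a fixed bias on the incipient infinite cluster of bond percolation on $\Z^d$. For every $d\geq 2$ and every non-trivial bias, we prove that the displacement after $n$ steps is at most a power of $\log n$, as predicted by physicists, and that the walk spends all but an arbitrarily small fraction of its time on a number of sites that does not grow with $n$. In three dimensions we show in addition that the mean displacement is of exact order $\log n$, that the quenched law at time $n$ is concentrated on boundedly many sites, and that the walk ages. The proofs require neither a scaling limit for the cluster nor any tree-like structure.
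\end{abstract}

\section{Introduction}

A particle driven through a disordered medium need not move faster when the driving field is made stronger. The standard model for this effect is the biased random walk on a supercritical percolation cluster of $\Z^d$, for which Barma and Dhar \cite{BD} predicted that the speed vanishes once the bias exceeds a critical value. Zero speed for large bias was established in \cite{BGP,Sz}, and the existence of a sharp threshold in \cite{FH}. At the percolation threshold a far more drastic slowdown is expected, caused both by dead ends that point along the field and by stretches of the backbone that point against it. The prediction is that, for any bias, the displacement grows only like a power of the logarithm of time. See \cite{DS} for this prediction, \cite{St} for simulations, and \cite{BF} for a mathematical survey.

Rigorous work on the critical case has concentrated on substitutes for the critical cluster. Croydon \cite{Cr} modelled the backbone by the range of a simple random walk in dimension $d\geq5$, and proved localisation on the scale $\log n$ by a reduction to Sinai's one-dimensional walk \cite{Sinai}. Croydon, Fribergh and Kumagai \cite{CFK} studied dead ends by means of a critical Galton--Watson tree, and Andriopoulos \cite{Andri} treated a vanishing bias on a critical branching random walk. All of these environments are essentially paths or trees. Here we treat the percolation cluster itself. We do so in all dimensions, including the intermediate ones, where planar methods and the lace expansion are both unavailable.

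To define the model, let $\bQ$ be the law of critical nearest-neighbour bond percolation on $\Z^d$. Write $|\cdot|$ for the supremum norm, $B_N:=\{x\in\Z^d:|x|\leq N\}$, $\partial B_N:=\{x\in\Z^d:|x|=N\}$, and
\[\pi(N):=\bQ(0\conn\partial B_N),\qquad W(m,N):=\bQ(B_m\conn\partial B_N).\]
Let $\bP$ be any weak limit point of $\bQ(\,\cdot\,|\,0\conn\partial B_N)$ as $N\to\infty$. Limit points exist by compactness, and we will not need uniqueness; for $d=2$ this is Kesten's construction \cite{Kes}. Under $\bP$ the open cluster $\G$ of the origin is infinite, and is called the incipient infinite cluster. As in \cite{Cr}, fix a bias parameter $\beta>1$ and give each open edge $\{x,y\}$ the conductance
\[\mu_{xy}:=\beta^{\max\{x^{(1)},y^{(1)}\}},\]
where $x^{(1)}$ is the first coordinate of $x$. The biased random walk $X=(X_n)_{n\geq0}$ jumps from $x$ to $y$ with probability $\mu_{xy}/\mu(x)$, where $\mu(x):=\sum_y\mu_{xy}$. Its quenched law from $x$ is denoted $\bP^\G_x$, and its annealed law is $\mathbb{P}:=\int\bP_0^\G(\cdot)\,{\rm d}\bP$. The maximal displacement and the local times are
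\[M_n:=\max_{m\leq n}|X_m|,\qquad L_n(x):=\#\{0\leq m<n:X_m=x\}.\]

\begin{thm}\label{alld}
Let $d\geq2$ and $\beta>1$.

\noindent(a) There exist $c,C\in(0,\infty)$ such that, $\mathbb{P}$-a.s., for all large $n$,
\[c\log n\leq M_n\leq(\log n)^C.\]
(b) For every $\gamma\in(0,1)$,
\[\sup_{n\geq1}\mathbb{E}\sum_{x\in\Z^d}\left(\frac{L_n(x)}{n}\right)^\gamma<\infty.\]
\end{thm}

\begin{rem}
A site that is not among the $K$ most visited has $L_n(x)\leq n/K$. So, by (b), the expected fraction of the first $n$ steps spent outside the $K$ most visited sites is at most $CK^{\gamma-1}$, uniformly in $n$. For concentration of this strength for Sinai's walk, see \cite{Andre,GPS,Gol}.
\end{rem}

In the physical dimension we identify the power of the logarithm, and describe the walk at a fixed time. Put $r_n:=\log n/\log\beta$.

\begin{thm}\label{three}
Let $d=3$ and $\beta>1$.

\noindent(a) There exist $c,C\in(0,\infty)$, independent of $\beta$, such that for all large $n$,
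\[c\,r_n\leq\mathbb{E}X_n^{(1)}\leq\mathbb{E}M_n\leq C\,r_n.\]
Moreover, $\limsup_{n}\mathbb{P}(M_n\geq Ar_n)\leq Ce^{-cA}$ for all $A\geq 1$, and $\lim_{\eta\downarrow0}\limsup_{n}\mathbb{P}(X_n^{(1)}\leq\eta r_n)=0$.

\noindent(b) For every $\varepsilon>0$ there exist $K<\infty$ and $\G$-measurable sets $S_n$, each of at most $K$ sites, such that
\[\liminf_{n\to\infty}\mathbb{P}(X_n\in S_n)\geq1-\varepsilon.\]
(c) For every $\varepsilon>0$,
\[\lim_{\eta\downarrow0}\limsup_{n\to\infty}\mathbb{P}\left(\left|X_{\lfloor n^{1+\eta}\rfloor}-X_n\right|>\varepsilon\log n\right)=0.\]
\end{thm}

\begin{rem}
As in the model of \cite{Cr}, a stronger field produces a smaller displacement. The proof of the upper bounds in (a) applies to the walk on any subgraph of $\G$, so backbone traps alone are enough to cause the logarithmic slowdown. We do not prove that $X_n/\log n$ converges in distribution, nor that the sites of $S_n$ lie in a single trap. For $d\geq4$, our argument does not give the optimal exponent in Theorem \ref{alld}(a).
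\end{rem}

Apart from the Harris and BK inequalities (see \cite{Gri}), we use two recent results on percolation. The first is due to Feng \cite[Theorem 1]{Feng}, and is classical for $d=2$: in every dimension $d\geq2$ there exist $c,C,\alpha\in(0,\infty)$ such that
\begin{equation}\label{feng}
cN^{-(d-1)/2}\leq\pi(N)\leq CN^{-\alpha},\qquad N\geq1.
\end{equation}
The second is due to Guo, Li and Zeng \cite[Theorem 1.1]{GLZ}: for $d=3$ there exist $0<\kappa\leq a<1$ and $c,C\in(0,\infty)$ such that, for $1\leq m\leq N$,
\begin{equation}\label{glz}
c\left(\frac mN\right)^a\leq W(m,N)\leq C\left(\frac mN\right)^\kappa,\qquad cW(m,N)\leq\frac{\pi(N)}{\pi(m)}\leq CW(m,N).
\end{equation}
Both are at present preprints, and \cite{GLZ} draws on a companion paper announced there. Theorem \ref{alld} uses only (\ref{feng}). The proof of Theorem \ref{three} works in any dimension in which (\ref{glz}) holds with $a<d/2$.

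Theorem \ref{alld}(a) is proved by finding traps in territory that the walk has not yet seen, as is familiar from the supercritical setting \cite{BGP,FH,Sz}. The main new argument is the one for Theorem \ref{alld}(b). Attaching a dead end of height $k$ above a site multiplies the time spent there by about $\beta^k$. At criticality this operation has a cost in probability that is subexponential in $k$, even if the connection to infinity has to be rerouted around the dead end. If the walk typically divided its time between many sites, then any one of them could be turned into a trap that holds the walk at the final time, and the probabilities of these outcomes would add up to more than one.

The main difficulty in Theorem \ref{three} is that the cluster is expected to have loops on all scales, so that there is no one-dimensional potential to work with. We first show that every open path has to backtrack by an amount comparable to its diameter, adapting the tortuosity argument of Aizenman and Burchard \cite{AB}. We then control the peaks and passes of the cluster by a counting argument in the spirit of Burton and Keane \cite{BuK}. The last step, in which the walk is shown to reach the extremity of a trap and is then bounded by the invariant measure, follows \cite{Cr} and \cite[Section 2.5]{Zei}.

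Theorem \ref{alld} is proved in Section \ref{allsec}, and Theorem \ref{three} in Section \ref{threesec}.

\section{Biased random walk on the critical cluster in any dimension}\label{allsec}

In this section $d\geq2$ is arbitrary. We regard the first coordinate direction $e_1$ as vertical, call $x^{(1)}$ the height of $x$, and write $x=(x^{(1)},x^\perp)$. Thus the walk prefers to climb. The edge $\{y,y+e_1\}$ is denoted $\up(y)$, and an edge is said to be in a set if both of its endpoints are. The constants $c,C$ may change from line to line.

We start with two standard estimates for reversible chains (see \cite[Chapter 2]{LP}). Every non-isolated vertex satisfies $\beta^{x^{(1)}}\leq\mu(x)\leq2d\beta^{x^{(1)}+1}$. Reversing paths therefore gives
\begin{equation}\label{rev}
\bP_x^\G(X_m=y)\leq\frac{\mu(y)}{\mu(x)}\leq C\beta^{y^{(1)}-x^{(1)}},
\end{equation}
and the same bound for the expected number of visits to $y$ before the first return to $x$. Next, suppose that $x$ is joined to a set $S$ by an open path of at most $N$ edges that stays at heights at least $x^{(1)}-s$. Bounding the effective resistance by the resistance of this path, we have from any starting point that
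\begin{equation}\label{green}
\bE^\G(\mbox{number of visits to $x$ before hitting $S$})\leq CN\beta^s.
\end{equation}

The following lemma supplies the pieces from which traps will be built. The reflection argument in (i) is well known; see \cite{Cerf}, for example.

\begin{lem}\label{blocks}
There exists $C_0=C_0(d)$ such that the following hold for every integer $k\geq2$.

\noindent(i) $\bQ(0\conn2ke_1\mbox{ in }B_k\cup(2ke_1+B_k))\geq k^{-C_0}$, and $\bQ(0\conn x)\geq k^{-C_0}$ for all $x\in B_k$.

\noindent(ii) There exist an integer $w\in[k,k^{C_0}]$ and $z\in\Z^d$ with $z^{(1)}=w$ such that, with $\bQ$-probability at least $k^{-C_0}$, the cluster of $0$ contains $z$ and is contained in $[0,w]\times[-w,w]^{d-1}$.
\end{lem}

\begin{proof}
By symmetry, some $v\in\partial B_k$ of height $k$ is connected to $0$ in $B_k$ with probability at least $\pi(k)/|\partial B_k|$. Reflecting in the hyperplane at height $k$, and applying the Harris inequality and (\ref{feng}), we obtain the first claim of (i). The second follows by changing one coordinate at a time, with single edges used to correct parity.

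For (ii), use (\ref{feng}) to choose $N\leq k^C$ with $\pi(N)\leq\pi(k)/2$. With probability at least $\pi(k)/2$, the cluster of $0$ has supremum-norm diameter in $[k,2N]$. So for some $w$ in this interval, with probability at least $\pi(k)/(4dN)$, the diameter equals $w$ and is attained in the first coordinate. The cluster then contains vertices $x,x'\in B_w$ whose heights differ by $w$, and lies in $x+[0,w]\times[-w,w]^{d-1}$. Take a union bound over the pair $(x,x')$, and translate by $-x$.
\end{proof}

One consequence is a crude comparison of $\bP$ with $\bQ$. If the event $F$ is determined by the edges in $B_R$, where $2\leq R<N$, then $\bQ(F\cap\{0\conn\partial B_N\})\leq\bQ(F)W(R,N)$. By the Harris inequality, $W(R,N)\leq\sum_{x\in B_R}\pi(N)/\bQ(0\conn x)$. Hence
\begin{equation}\label{crude}
\bP(F)\leq R^C\bQ(F).
\end{equation}

We now stack finite clusters to form dead ends (cf.\ \cite[Section 8.4]{Gri}). Fix a pair $(w,z)$ from Lemma \ref{blocks}(ii) and an integer $j\geq1$. Given $y\in\Z^d$, let $y_0:=y$ and $y_{i+1}:=y_i+(w+2,(-1)^iz^\perp)$. We say that there is a \emph{spike} at $y$ if $\up(y_j)$ is closed and, for $0\leq i<j$:
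\begin{itemize}
\item the two vertical edges at $y_i+e_1$ are open, and the other edges at this vertex are closed;
\item after the edges $\up(y_i+e_1)$ and $\up(y_{i+1})$ are removed, the cluster of $y_i+2e_1$ contains $y_{i+1}$ and is contained in $y_i+2e_1+[0,w]\times[-w,w]^{d-1}$.
\end{itemize}
The spike itself is the finite open subgraph so described. It is attached to the rest of the configuration only by the edge $\up(y)$, and its tip $y_j$ lies at height $j(w+2)$ above $y$. The listed conditions concern disjoint sets of edges, and so
\begin{equation}\label{spikeprob}
\bQ(\mbox{there is a spike at }y)\geq w^{-C_1j},
\end{equation}
where $C_1=C_1(d)$. Let $H$ be the least integer exceeding $j(w+2)$ that is congruent to $1$ modulo $2w$, and set
\[U(y):=y+[1,H]\times[-6w,6w]^{d-1}.\]
Whether there is a spike at $y$ is determined by $\up(y)$ and the edges in $U(y)$.

Our first application is to confine the walk.

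\begin{lem}\label{confine}
There exists $C<\infty$ such that $\mathbb{P}(M_n\geq(\log n)^C)\leq C/n$ for all $n\geq3$. In particular, the expected number of sites visited by time $n$ is at most $C(\log n)^{C}$.
\end{lem}

\begin{proof}
We may assume that $n$ is large. Put $k:=\lceil(d+3)r_n\rceil$, take $w\in[k,k^{C_0}]$ from Lemma \ref{blocks}(ii), and let $j=1$, so that $H=2w+1$. We first work under $\mathbb{Q}:=\int\bP_0^\G(\cdot)\,{\rm d}\bQ$, with the walk staying put if the origin is isolated. Define
\[\psi(x):=x^{(1)}+\frac{|x^\perp|}{12w},\qquad\sigma_i:=\inf\{m\geq0:\psi(X_m)\geq8wi\},\quad i\geq0.\]
Condition on a trajectory up to time $\sigma_i\leq n$, and write $y=X_{\sigma_i}$. On $\{y\}\cup U(y)$ we have $8wi\leq\psi<8w(i+1)$, so no vertex of this set was visited before $\sigma_i$. The quenched probability of the trajectory depends only on the edges incident to vertices visited before $\sigma_i$. Thus, conditionally, there is a spike at $y$ with probability at least $w^{-C_1}$.

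Suppose that there is one. The resistance between $y$ and the tip is at most $|U(y)|\beta^{-y^{(1)}}$, so the walk reaches the tip before returning to $y$ with probability at least $cw^{-d}$. By (\ref{rev}), it then hits $y$ in the next $n$ steps with probability at most $Cn\beta^{-w}\leq1/2$. It follows that
\[\mathbb{Q}(\sigma_{i+1}>n\,|\,\sigma_i\leq n)\geq u:=cw^{-C_1-d}.\]
Hence $\mathbb{Q}(\sigma_I\leq n)\leq n^{-2}$ for $I:=\lceil2u^{-1}\log n\rceil$. Also, by (\ref{rev}), the walk reaches height $-k$ by time $n$ with probability at most $Cn^{d+1}\beta^{-k}\leq Cn^{-2}$. Outside these two events, $M_n<R:=12w(8wI+k)$, and $R$ is at most a power of $\log n$. Since $\bP_0^\G(M_n\geq R)$ is determined by the edges in $B_R$, (\ref{crude}) yields $\mathbb{P}(M_n\geq R)\leq CR^Cn^{-2}\leq C/n$.
\end{proof}

For localisation we cannot afford the factor $R^C$ in (\ref{crude}), and so must insert spikes directly under $\bP$. We use long thin spikes, which leave room for the connection to infinity to pass around them. Let $\xi_y$ denote the states of all edges other than $\up(y)$ and the edges in $U(y)$.

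\begin{lem}\label{surgery}
For every $\varepsilon>0$, there exist a pair $(w,z)$ and constants $c,C\in(0,\infty)$ such that the following holds for all $k\geq1$, with $j=\lceil k/w\rceil$. A spike at $y$ has $\bQ$-probability at least $ce^{-\varepsilon k}$. Moreover, if $0\notin U(y)$ and $f\geq0$ is measurable, then
\[\bE\left(f(\xi_y);\,\up(y)\mbox{ is closed}\right)\leq Ce^{\varepsilon k}\,\bE\left(f(\xi_y);\,\mbox{there is a spike at }y\right).\]
\end{lem}

\begin{proof}
Every edge involved in the definition of a spike at $y$ is incident to the set
\[Z:=\{y+e_1\}\cup\left(y+[2,j(w+2)]\times[-2w,2w]^{d-1}\right).\]
Call the edges in $U(y)\setminus Z$ free. Let $\partial$ be the set of vertices of $U(y)$, other than $y+e_1$, that have a neighbour outside $U(y)$. We first bound from below the probability that two given vertices $v,v'\in\partial$ are connected by open free edges.

Write $H=2w(I+1)+1$, so that $I\leq j$, and consider the two columns of nodes
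\[y+(w+1+2wi)e_1\pm4we_2,\qquad0\leq i\leq I.\]
The translates of $B_w$ centred at these nodes lie in $U(y)\setminus Z$. By Lemma \ref{blocks}(i), consecutive nodes of a column are therefore connected by open free edges with probability at least $w^{-C_0}$. Each vertex of $\partial$ can be joined to a node by a path of $O(w)$ free edges, by moving along $\partial$ and then inwards. The two top nodes can be joined to each other by such a path through the top face of $U(y)$. The Harris inequality and (\ref{spikeprob}) thus give
\[\bQ(\mbox{there is a spike at $y$, and $v\conn v'$ by free edges})\geq c(w)\,w^{-(2C_0+C_1)j}.\]
Choose $w$ so large that $(2C_0+C_1)w^{-1}\log w\leq\varepsilon$. The right-hand side is then at least $ce^{-\varepsilon k}$.

Now take $N$ with $U(y)\subseteq B_{N-1}$. Fix a value of $\xi_y$ that can be completed to a configuration in which $\up(y)$ is closed and $0\conn\partial B_N$, and consider an open path from $0$ to $\partial B_N$ in that configuration. If the path avoids $U(y)$, then it is open in every completion of $\xi_y$. Otherwise, its first and last vertices $v,v'$ in $U(y)$ belong to $\partial$, and its parts before $v$ and after $v'$ are open in every completion. In both cases,
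\[\bQ(\mbox{spike at }y,\ 0\conn\partial B_N\,|\,\xi_y)\geq ce^{-\varepsilon k}\geq ce^{-\varepsilon k}\,\bQ(\up(y)\mbox{ closed},\ 0\conn\partial B_N\,|\,\xi_y).\]
For all other values of $\xi_y$, the last probability is zero. Multiply by $f(\xi_y)/\pi(N)$, integrate, and let $N\to\infty$ along the sequence defining $\bP$. This proves the inequality when $f$ depends on finitely many edges, and the monotone class theorem extends it to all $f$.
\end{proof}

For the rest of the section, fix $\varepsilon>0$ and the corresponding $(w,z)$, and allow constants to depend on them. For a given $k$ we take $j=\lceil k/w\rceil$. Then $|U(y)|\leq Ck$, and the tip of a spike at $y$ is more than $k$ above $y$. Call a visit to $y$ at time $m$ \emph{exposed} if none of $X_0,\dots,X_m$ lies in $U(y)$, and let $\Lambda_n(y)$ be the number of exposed visits to $y$ before time $n$. The next lemma is the central estimate.

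\begin{lem}\label{key}
If $n\geq3$, $1\leq k\leq r_n/2$ and $\ell:=n\beta^{-k}$, then
\[\sum_{y\in\Z^d}\mathbb{E}\left(\Lambda_n(y)\wedge\ell\right)\leq Cke^{\varepsilon k}\ell.\]
\end{lem}

\begin{proof}
If $\up(y)$ is open, then each visit to $y$ is followed by a step into $U(y)$ with probability at least $1/(2d)$. The total contribution of such sites is therefore at most $2d$ times the expected number of sites visited by time $n$. By Lemma \ref{confine}, this is at most $C\sqrt n\leq C\ell$.

It remains to deal with the case when $\up(y)$ is closed. We may assume that $0\notin U(y)$, as otherwise $\Lambda_n(y)=0$. Kill the walk at an independent time $T$ that equals $m\geq 0$ with probability $n^{-1}(1-n^{-1})^m$. Since $T+1\geq n$ with probability at least $1/e$, it is enough to bound the sum with $\Lambda_{T+1}$ in place of $\Lambda_n$.

For the configuration with $\up(y)$ closed, let $h$ be the quenched probability that the walk from $0$ reaches $y$ by time $T$ without entering $U(y)$. Let $1-\theta$ be the quenched probability that the walk from $y$ returns to $y$ by time $T$ without entering $U(y)$. Both are functions of $\xi_y$. Define
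\[f(\xi_y):=h\min\{\ell,\theta^{-1}\},\]
with $f=0$ if $0$ or $y$ is isolated in this configuration. By the Markov property, $\bP$-a.s.\ on the event that $\up(y)$ is closed,
\begin{equation}\label{old}
\bE_0^\G\left(\Lambda_{T+1}(y)\wedge\ell\right)\leq f(\xi_y).
\end{equation}

Now suppose that $f(\xi_y)>0$, and consider a configuration with the same $\xi_y$ and a spike at $y$. The transition probabilities from vertices outside $\{y\}\cup U(y)$ are unchanged, so the walk reaches $y$ by time $T$ with probability at least $h$. Let $p$ be the probability that the walk from $y$ steps into the spike and is killed before returning to $y$. Killing amounts to joining each vertex $x$ to a cemetery by an edge of conductance $\mu(x)/(n-1)$. A path from $y$ to the tip, followed by the edge from the tip to the cemetery, has resistance at most $(Ck+\ell)\beta^{-y^{(1)}}$. Since $\ell\geq\sqrt n\geq ck$, we deduce that $p\geq c/\ell$.

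Call an excursion from $y$ a failure if it neither steps into the spike, nor returns to $y$ alive without entering $U(y)$. Conditionally on not using $\up(y)$, the first step from $y$ has the same law as in the previous configuration. Hence a failure has probability
\[\frac1n+\left(1-\frac{\mu_{y,y+e_1}}{\mu(y)}\right)\left(\theta-\frac1n\right)\leq\theta.\]
Considering the first excursion that either fails or is killed in the spike, we obtain
\begin{equation}\label{new}
\bP_0^\G(X_T\in U(y))\geq\frac{hp}{p+\theta}\geq\frac{c}{\ell}f(\xi_y).
\end{equation}
Together, (\ref{old}), Lemma \ref{surgery} and (\ref{new}) imply
\[\mathbb{E}\left(\Lambda_{T+1}(y)\wedge\ell;\,\up(y)\mbox{ is closed}\right)\leq Ce^{\varepsilon k}\ell\,\mathbb{P}(X_T\in U(y)).\]
Finally, $\sum_y\mathbb{P}(X_T\in U(y))=|U(0)|\leq Ck$.
\end{proof}

To pass from exposed visits to all visits, we use a simple observation. Define the cone below $y$ by
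\[\Delta(y):=\left\{x\in\Z^d:|x-y|\leq6w\left(y^{(1)}-x^{(1)}\right)\right\}.\]
Then, for any finite $S\subset\Z^d$ and $x\in S$,
\begin{equation}\label{climb}
\mbox{there exists $y\in S$ such that $x\in\Delta(y)$ and $U(y)\cap S=\emptyset$.}
\end{equation}
Indeed, start from $y=x$, and replace $y$ by a vertex of $U(y)\cap S$ for as long as this is possible. A move that gains height $t\geq1$ has length at most $6wt$.

\begin{proof}[Proof of Theorem \ref{alld}]
Put $s:=\lfloor r_n/4\rfloor$. As $\G$ is infinite, each of its vertices in $B_s$ is connected to $\partial B_s$ within $B_s$. Summing (\ref{green}) over these vertices, we find that the expected time to hit $\partial B_s$ is at most $Cs^{2d}\beta^{2s}$. Hence $\mathbb{P}(M_n<s)\leq Cs^{2d}n^{-1/2}$. Part (a) follows from this bound and Lemma \ref{confine}, by the Borel--Cantelli lemma along powers of two and the monotonicity of $M_n$.

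For (b), let $n\geq3$, $k_n:=\lfloor r_n/2\rfloor$ and $1\leq k\leq k_n$. With $\ell$ and $\Lambda_n$ defined from $k$ as above, set
\[\Sigma_k:=\bigcup_{y:\,\Lambda_n(y)\geq\ell}\left\{x\in\Delta(y):y^{(1)}-x^{(1)}\leq k\right\}.\]
By Lemma \ref{key},
\begin{equation}\label{size}
\mathbb{E}|\Sigma_k|\leq Ck^{d+1}e^{\varepsilon k}\leq Ce^{2\varepsilon k}.
\end{equation}

Suppose that $m<n$ and $X_m\notin\Sigma_k$. Apply (\ref{climb}) with $x=X_m$ and $S=\{X_0,\dots,X_m\}$ to obtain a site $y$. The last visit to $y$ up to time $m$ is exposed; say it is the $i$th visit to $y$. The time $m$ belongs to the excursion from $y$ that starts with this visit, and $X_m\in\Delta(y)$. Since $X_m\notin\Sigma_k$, either $i<\ell$, or $X_m$ is more than $k$ below $y$.

By the excursion version of (\ref{rev}), an excursion from $y$ spends expected time at most $C$ in $\Delta(y)$, and at most $Ck^d\beta^{-k}$ in the part of $\Delta(y)$ that is more than $k$ below $y$. Whether a visit is exposed is known at the time of that visit. So the strong Markov property gives
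\[\mathbb{E}\sum_{x\notin\Sigma_k}L_n(x)\leq C\sum_y\mathbb{E}\left(\Lambda_n(y)\wedge\ell\right)+Ck^d\beta^{-k}\sum_y\mathbb{E}\Lambda_n(y).\]
Using Lemma \ref{key} and $\sum_y\Lambda_n(y)\leq n$, we conclude that
\begin{equation}\label{outside}
\mathbb{E}\sum_{x\notin\Sigma_k}\frac{L_n(x)}{n}\leq Ce^{2\varepsilon k}\beta^{-k}.
\end{equation}

Let $\Sigma_0:=\emptyset$ and $\Sigma_{k_n+1}:=\{X_0,\dots,X_{n-1}\}$. Then (\ref{outside}) also holds for $k=0$, and by Lemma \ref{confine} the final bound in (\ref{size}) also holds for $k=k_n+1$. Every visited site lies in $\Sigma_{k+1}\setminus\Sigma_k$ for some $0\leq k\leq k_n$. Thus, by H\"older's inequality,
\[\mathbb{E}\sum_x\left(\frac{L_n(x)}n\right)^\gamma\leq\sum_{k=0}^{k_n}\left(\mathbb{E}|\Sigma_{k+1}|\right)^{1-\gamma}\Bigg(\mathbb{E}\sum_{x\notin\Sigma_k}\frac{L_n(x)}n\Bigg)^{\gamma}\leq C\sum_{k=0}^\infty e^{2\varepsilon k}\beta^{-\gamma k}.\]
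The series converges if $\varepsilon$ was chosen so that $2\varepsilon<\gamma\log\beta$.
\end{proof}

\section{Biased random walk on the critical cluster in three dimensions}\label{threesec}

From now on $d=3$, although we continue to write $d$ in order to show where the dimension enters. Diameters are Euclidean in this section. Our first step is a scale-invariant replacement for (\ref{crude}), based on a second moment calculation of the kind found in \cite{BCKS}. Write $F_x$ for the translate of an event $F$ by $x$.

\begin{lem}\label{transfer}
Let $1\leq\rho\leq R$ be integers, and let $F$ be determined by the edges in $B_R$. Then
\[\bP(F)\leq C(R/\rho)^a\,\bQ\Big(\bigcup_{x\in B_\rho}F_x\Big)^{1/2}.\]
If in addition $F$ does not depend on the edges in $B_\rho$, then $\bP(F)\leq C(R/\rho)^a\bQ(F)$.
\end{lem}

\begin{proof}
Let $E:=\{0\conn\partial B_\rho\}$. For $N>R$ we have $\bQ(F\cap\{0\conn\partial B_N\})\leq\bQ(F\cap E)W(R,N)$, and so (\ref{glz}) implies
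\[\bP(F)\leq\frac{C\bQ(F\cap E)}{\pi(R)}\leq C(R/\rho)^a\,\frac{\bQ(F\cap E)}{\pi(\rho)}.\]
This gives the second claim. For the first, let $x,y\in B_\rho$ be at distance $t\geq1$. On $E_x\cap E_y$ there are open paths from $x$ and $y$ to distance $\lfloor t/3\rfloor$, in disjoint boxes. If $2t\leq\rho$, then there is also an independent crossing from $x+B_{2t}$ to $x+\partial B_\rho$. Since $\pi(\lfloor t/3\rfloor)\leq C\pi(2t)$, it follows in either case from (\ref{glz}) that $\bQ(E_x\cap E_y)\leq C(\rho/t)^a\pi(\rho)^2$. Also $\bQ(E_x)\leq C\rho^a\pi(\rho)^2$. Hence $\sum_{x\in B_\rho}\mathbf{1}_{E_x}$ has second moment at most $C\rho^{2d}\pi(\rho)^2$. By translation invariance and the Cauchy--Schwarz inequality,
\[|B_\rho|\,\bQ(F\cap E)=\sum_{x\in B_\rho}\bQ(F_x\cap E_x)\leq C\rho^d\pi(\rho)\,\bQ\Big(\bigcup_{x\in B_\rho}F_x\Big)^{1/2}.\qedhere\]
\end{proof}

We will also use that, for every $\lambda\geq1$,
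\begin{equation}\label{block}
\inf_{\rho\geq1}\bQ\left(B_{\lambda\rho}\mbox{ contains no open path of diameter at least }\rho\right)>0.
\end{equation}
To see this, choose an integer $N$ such that $W(m,Nm)\leq1/2$ for all $m$. Cover $B_{\lambda\rho}$ by boundedly many translates of $B_m$, where $m=\lfloor\rho/(4N\sqrt d)\rfloor$, and apply the Harris inequality. (If $m=0$, simply close every edge.) By (\ref{block}) and the BK inequality, the maximal number of disjoint open paths of diameter at least $\rho$ in $B_{\lambda\rho}$ has a mean that is bounded in $\rho$.

Say that a nearest-neighbour path $\Gamma$ is \emph{$D$-ascending} if $\Gamma_t^{(1)}\geq\Gamma_s^{(1)}-D$ whenever $s\leq t$. Up to time $n$, the walk is unlikely to follow any path that is not $O(\log n)$-ascending. The following result shows that such paths cannot go far.

\begin{propn}\label{ascend}
There exist $c,C,D_0\in(0,\infty)$ such that, for all $D\geq D_0$ and $A>0$,
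\[\bQ\left(\mbox{an open $D$-ascending path of diameter at least $AD$ starts in $B_D$}\right)\leq Ce^{-cA}.\]
\end{propn}

\begin{proof}
For $\rho\geq1$, cut a path $\Gamma$ into successive \emph{$\rho$-pieces}, each ending as soon as its diameter is at least $\rho$, and a remainder of diameter less than $\rho$. Let $N_\rho(\Gamma)$ be the number of pieces. This is the largest possible number of non-overlapping subpaths of diameter at least $\rho$, so it is superadditive under concatenation. Each piece has diameter less than $\rho+1$, and so
\begin{equation}\label{count}
N_\rho(\Gamma)\geq\frac{\diam\Gamma}{\rho+1}-1.
\end{equation}

Call a set $\mathcal{F}$ of paths \emph{$\rho$-sparse} if, for every $x$, the probability that an open path of $\mathcal{F}$ with diameter in $[\rho,2\rho]$ starts in $x+B_\rho$ is at most $\varepsilon_0$. We claim that $\varepsilon_0=\varepsilon_0(d)>0$ can be chosen so that every $\rho$-sparse set satisfies, for all $x$ and $m$,
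\begin{equation}\label{peierls}
\bQ\left(\begin{array}{c}\mbox{an open self-avoiding path from $x+B_\rho$ has at least}\\ \mbox{$m$ $\rho$-pieces, of which at least half belong to $\mathcal{F}$}\end{array}\right)\leq2^{1-m}.
\end{equation}
Indeed, for a path with exactly $i$ pieces, record a point of $\lfloor\rho\rfloor\Z^d$ within distance $\rho$ of the start of each piece, and record which pieces belong to $\mathcal{F}$. There are at most $C^i$ possible records. The pieces are edge-disjoint, so by the BK inequality each relevant record occurs with probability at most $\varepsilon_0^{i/2}$. It suffices to take $C\varepsilon_0^{1/2}\leq1/2$.

Next, we show that long open paths are rarely flat. A slab of width $u$ is the closed region between two parallel hyperplanes, of any orientation, at distance $u$. Let $S$ be a slab of width $u\geq1$, let $L$ be a positive integer, and let $p$ be the probability that an open path in $S$ with diameter in $[Lu,2Lu]$ starts in $x+B_{Lu}$. The translates of $S$ by multiples of $\lceil2u\sqrt d\,\rceil$ in a suitable coordinate direction are disjoint. We thus obtain $L$ independent events of probability $p$, each of which produces an open path of diameter at least $Lu$ in $x+B_{CLu}$. By (\ref{block}), $(1-p)^L\geq c$. So, for some $L=L(d)$, the set of paths in $S$ is $Lu$-sparse.

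A path of diameter at least $\rho$ can be stopped at distance $\rho/2$ from its start and then loop-erased. Hence, by (\ref{count}) and (\ref{peierls}), an open path in $S$ of diameter at least $\rho$ starts in a given translate of $B_{Lu}$ with probability at most $Ce^{-c\rho/u}$. Let $\zeta\in(0,1)$, $\rho\geq1/\zeta$ and $u=3\zeta\rho$. There is a family of at most $C\zeta^{-d}$ slabs of width $u$ such that the intersection of $x+B_{3\rho}$ with any slab of width $\zeta\rho$ lies in one of them. Also, $x+B_\rho$ is covered by $C\zeta^{-d}$ translates of $B_{Lu}$. Fix $\zeta$ so small that $C\zeta^{-2d}e^{-c/\zeta}\leq\varepsilon_0$. Then, for every $\rho\geq1/\zeta$, the set of paths that lie in some slab of width $\zeta\rho$ is $\rho$-sparse. We call a $\rho$-piece \emph{flat} if it belongs to this set.

Choose $\lambda\geq 2$, $D_0\geq1$ and $J\in\mathbb{N}$ so that
\[\left(1+\frac{\zeta^2}{8}\right)\frac{\lambda D_0}{D_0+1}-2\geq\left(1+\frac{\zeta^2}{16}\right)\lambda,\qquad\left(1+\frac{\zeta^2}{16}\right)^J>\frac{32}{\zeta},\]
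and put $\rho_i:=8\lambda^iD/\zeta$ for $0\leq i\leq J$. Stopping and loop-erasure preserve the ascending property. So, on the event in the statement, there is an open self-avoiding $D$-ascending path $\Gamma$ from $B_D$ with $\diam\Gamma\geq AD/2$. Write $N_i:=N_{\rho_i}(\Gamma)$. We may assume that $A$ is large, so that $N_i\geq cA\geq1$ for all $i\leq J$. In view of (\ref{peierls}), it is enough to show that, for some $i\leq J$, at least half of the $\rho_i$-pieces of $\Gamma$ are flat. Suppose that this is not so.

A non-flat $\rho$-piece contains two points at distance at least $\rho$, and a third point at distance more than $\zeta\rho/2$ from the line through them. In whichever order these three points are visited, the two successive distances add up to at least $\rho\min\{\sqrt{1+\zeta^2},1+\zeta/2\}\geq(1+\zeta^2/4)\rho$. By (\ref{count}) and superadditivity, $N_{\rho_i}$ is therefore at least $(1+\zeta^2/4)\rho_{i+1}/(\rho_i+1)-2$ on a non-flat $\rho_{i+1}$-piece. On any $\rho_{i+1}$-piece it is at least $\rho_{i+1}/(\rho_i+1)-1$. Summing over the pieces gives $N_i\geq(1+\zeta^2/16)\lambda N_{i+1}$. As $\diam\Gamma\leq4\rho_JN_J$, it follows that
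\[\rho_0N_0\geq\left(1+\zeta^2/16\right)^J\rho_JN_J>\frac8\zeta\diam\Gamma,\]
that is, $DN_0>\diam\Gamma$.

On the other hand, the heights on a non-flat $\rho_0$-piece range over an interval of length more than $\zeta\rho_0=8D$. Since $\Gamma$ is $D$-ascending, such a piece ends at least $6D$ higher than it starts. The other pieces and the remainder each lose height at most $D$. So $\Gamma$ gains height at least $\frac52DN_0-D\geq DN_0>\diam\Gamma$, which is impossible.
\end{proof}

We turn to the points that determine the location and depth of traps. Let $\prec$ be the lexicographic order on $\Z^d$. It is translation invariant, and $x\prec y$ whenever $y$ is higher than $x$. For integers $\rho\geq1$ and $k\geq0$, we say that $x$ is:
\begin{itemize}
\item a \emph{$\rho$-peak} if its cluster in $x+B_\rho$ meets $x+\partial B_\rho$, and has $x$ as its $\prec$-largest vertex;
\item \emph{$(k,\rho)$-high} if this cluster meets $x+\partial B_\rho$, and has no vertex higher than $x^{(1)}+k$;
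\item a \emph{$\rho$-pass} if it is joined by open edges to two distinct clusters of the configuration restricted to $\{v\in x+B_\rho:v\succ x\}$, both of which meet $x+\partial B_\rho$.
\end{itemize}
Each of these properties is determined by the edges in $x+B_\rho$.

\begin{lem}\label{peaks}
The $\bQ$-probability that $0$ is a $\rho$-peak or a $\rho$-pass is at most $C\rho^{-d}$. For every $\varepsilon>0$, there exists $C_\varepsilon$ such that $\bQ(0\mbox{ is $(k,\rho)$-high})\leq C_\varepsilon e^{\varepsilon k}\rho^{-d}$ for all $k$ and $\rho$.
\end{lem}

\begin{proof}
We may assume that $m:=\lfloor\rho/4\rfloor\geq2$. Let $N$ be the maximal number of disjoint open paths of diameter at least $m-1$ in $B_{2m}$, which has bounded mean. Note that $B_{2m}\subseteq x+B_{\rho-1}$ for $x\in B_m$. Distinct $\rho$-peaks in $B_m$ therefore have distinct clusters in $B_{2m}$, each of which meets $\partial B_{2m}$. So there are at most $N$ of them.

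To count passes, consider all the clusters of diameter at least $m-1$ that appear as the vertices of $B_{2m}$ are added in $\prec$-decreasing order. Any two are nested or disjoint, so they form a forest under inclusion. Its leaves are disjoint, and hence number at most $N$. Adding a $\rho$-pass $x\in B_m$ merges at least two of these clusters, and so creates a branch point of the forest. A finite forest has no more branch points than leaves, so $B_m$ contains at most $N$ passes. The first claim follows by translation invariance.

For the second, we may assume that $k\geq1$. Use the spikes of Lemma \ref{surgery}, with $\varepsilon/2$ in place of $\varepsilon$, and let $C_2$ be such that $U(y)\subseteq B_{C_2k}$ whenever $|y|\leq6wk$. The claim is trivial if $C_2k>\rho/2$, so suppose otherwise. Condition on the cluster $\mathcal{C}$ of $0$ in $B_\rho$, and suppose that it makes $0$ a $(k,\rho)$-high vertex. By (\ref{climb}), we can select $y\in\mathcal{C}$ with $y^{(1)}\geq0$, $|y|\leq6wk$ and $U(y)\cap\mathcal{C}=\emptyset$. The edge $\up(y)$ is closed, and the edges in $U(y)$ are unaffected by the conditioning. So, with conditional probability at least $ce^{-\varepsilon k/2}$, opening $\up(y)$ creates a spike at $y$.

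In the resulting configuration, the cluster of $0$ in $B_\rho$ is the union of $\mathcal{C}$ and the spike. Its $\prec$-largest vertex lies in the spike, and is a $\lfloor\rho/2\rfloor$-peak. Opening a specified edge changes probabilities by a bounded factor. Summing over the possible $y$, we obtain
\[ce^{-\varepsilon k/2}\,\bQ(0\mbox{ is $(k,\rho)$-high})\leq Ck^d\,\bQ\left(B_{C_2k}\mbox{ contains a $\lfloor\rho/2\rfloor$-peak}\right)\leq Ck^{2d}\rho^{-d}.\qedhere\]
\end{proof}

We can now list the properties of the environment that will be needed. Given $A\geq1$, $\delta\in(0,1/4)$, $\eta\in(0,1/8)$ and $K\in\mathbb{N}$, write
\[r:=r_n,\qquad R:=\lceil Ar\rceil,\qquad\rho:=\lfloor\delta r\rfloor,\qquad s_\pm:=\lfloor(1\pm2\eta)r\rfloor,\]
and let $Y_k$ be the set of $(k,\rho)$-high vertices in $B_{2R}$. Define $\mathcal{A}_n=\mathcal{A}_n(A,\delta,\eta,K)$ to be the event that:
\begin{enumerate}
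\item[(A1)] no open $s_+$-ascending path from $B_R$ reaches $\partial B_{2R}$;
\item[(A2)] $B_{2R}$ does not contain a $\rho$-peak $b$ and a $\rho$-pass $v$ with $s_-<b^{(1)}-v^{(1)}\leq s_+$;
\item[(A3)] $|Y_k|\leq K\beta^{k/2}$ for every $k\geq0$;
\item[(A4)] any $x,y\in Y_K$ whose heights differ by at most $K$ satisfy $|x-y|\leq2\rho$;
\item[(A5)] no $\lfloor r/2\rfloor$-peak in $B_R$ has its height in $[0,\eta r]$.
\end{enumerate}

\begin{lem}\label{good}
With constants that depend only on the indicated parameters,
\[\limsup_{n\to\infty}\bP(\mathcal{A}_n^c)\leq Ce^{-cA}+C\delta^{d/2-a}+C_{A,\delta}\,\eta^{1/2}+C_{A,\delta,\beta}\,K^{-1/2}.\]
\end{lem}

\begin{proof}
Properties (A1)--(A4) are determined by the edges in $B_{3R}$. By Lemma \ref{transfer}, applied with radii $R$ and $3R$, the $\bP$-probability that one of them fails is at most $C\sqrt p$, where $p$ is the $\bQ$-probability that it fails after translation by some element of $B_R$. We bound $p$ in each case, for large $n$.

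For (A1), cover $B_{2R}$ by $CA^d$ translates of $B_{s_+}$. Proposition \ref{ascend} then gives $p\leq CA^de^{-cA}$. For (A2), there are at most $C\eta rR^{2d-1}$ candidate pairs in $B_{3R}$. As $s_->2\rho$, the peak and pass events are independent, and so Lemma \ref{peaks} gives $p\leq C_{A,\delta}\eta$. For (A3), Markov's inequality and Lemma \ref{peaks} with $\varepsilon=\frac14\log\beta$ give $p\leq C_{A,\delta,\beta}/K$. For (A4), there are $O(r^{2d-1})$ candidate pairs, each having probability $O(r^{-2d})$ by independence, and so $p\to0$.

For (A5), first consider peaks in $B_{2\rho}$. By Lemma \ref{transfer} with radii $\rho$ and $\lceil r\rceil$, and Lemma \ref{peaks}, this box contains an $\lfloor r/2\rfloor$-peak with $\bP$-probability at most $C\delta^{-a}\delta^{d/2}$. Any $\lfloor r/2\rfloor$-peak is also a $\rho$-peak. The event that $B_R\setminus B_{2\rho}$ contains a $\rho$-peak with height in $[0,\eta r]$ does not depend on the edges in $B_\rho$. By the second part of Lemma \ref{transfer}, its $\bP$-probability is at most $C_{A,\delta}\eta$.
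\end{proof}

Call a vertex $b$ of $\G$ an \emph{$s$-summit} if no open path from $b$ to a vertex $\succ b$ stays at heights at least $b^{(1)}-s$. Let $\mathcal{S}$ be the set of $s_-$-summits, and $\tau$ the hitting time of $\mathcal{S}\cup\partial B_R$ by $X$. The next lemma shows that the walk reaches a summit by time $n$, and is afterwards found near it.

\begin{lem}\label{walk}
On $\mathcal{A}_n$ the following hold, where each $o(1)$ is deterministic and tends to $0$ as $n\to\infty$ with the other parameters fixed.

\noindent(i) With $\bP_0^\G$-probability $1-o(1)$, we have $\tau\leq n$, and either $X_\tau\in\partial B_R$ or $X_\tau^{(1)}>\eta r$.

\noindent(ii) For every $b\in\mathcal{S}\cap B_R$ and $m\leq n^{1+\eta}$,
\[\bP_b^\G\left(X_m\in Y_K,\ X_m^{(1)}\geq b^{(1)}-K,\ |X_m-b|\leq2\rho\right)\geq1-C_\beta K\beta^{-K/2}-o(1).\]
\end{lem}

\begin{proof}
Let $n$ be large. Since $\G$ is infinite, every element of $\mathcal{S}$ is an $\lfloor r/2\rfloor$-peak, and hence a $\rho$-peak.

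We first show that every $b\in\mathcal{S}\cap B_R$ is an $s_+$-summit. Suppose not, and consider the open self-avoiding paths from $b$ that stay at heights at least $b^{(1)}-s_+$ and end at their first vertex $\succ b$. These are $s_+$-ascending, so they lie in $B_{2R}$ by (A1). Choose one whose $\prec$-smallest vertex $v$ is as large as possible. As $b\in\mathcal{S}$, we have $s_-<b^{(1)}-v^{(1)}\leq s_+$. In particular, both ends of the path lie outside $v+B_\rho$. The two neighbours of $v$ on the path are not connected through vertices $\succ v$, since otherwise we could bypass $v$ and obtain a better path. Thus $v$ is a $\rho$-pass, contrary to (A2).

For (i), let $x_0$ be a vertex of $\G$ in $B_R$. If $x_i\notin\mathcal{S}$, then follow an open path from $x_i$ that stays at heights at least $x_i^{(1)}-s_-$, up to its first vertex $x_{i+1}\succ x_i$. The concatenation of these paths is $s_-$-ascending, so by (A1) it remains in $B_{2R}$. The procedure must therefore end in $\mathcal{S}$. Erasing loops, and summing (\ref{green}) over $x_0$, we find that
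\[\bE_0^\G\tau\leq CR^{2d}\beta^{s_-}\leq CR^{2d}n^{1-2\eta}=o(n).\]
Suppose that $\tau\leq n$ and $b=X_\tau\notin\partial B_R$, so that $b$ is an $s_+$-summit. If $b^{(1)}<0$, then $0\succ b$, and the walk must have visited a vertex of $B_R$ below height $-s_+$ on its way to $b$. By (\ref{rev}), this has probability at most $CnR^d\beta^{-s_+}=o(1)$. If $b^{(1)}\geq0$, then $b^{(1)}>\eta r$ by (A5).

For (ii), let $V$ be the cluster of $b$ among the vertices of height at least $b^{(1)}-s_+$. No vertex of $V$ is higher than $b$, so every path in $V$ is $s_+$-ascending, and $V\subseteq B_{2R}$. To leave $V$, the walk must first visit a vertex of $V$ at height $b^{(1)}-s_+$. By (\ref{rev}), it does so by time $n^{1+\eta}$ with probability at most $Cn^{1+\eta}R^d\beta^{-s_+}=o(1)$.

If $y\in V$ has height $b^{(1)}-k$ with $k\leq r/2$, then its cluster in $y+B_\rho$ is contained in $V$, and so $y\in Y_k$. Hence (\ref{rev}) and (A3) imply
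\[\bP_b^\G\left(X_m\in V,\ X_m^{(1)}<b^{(1)}-K\right)\leq C\sum_{k>K}K\beta^{k/2}\beta^{-k}+CR^d\beta^{-r/2}\leq C_\beta K\beta^{-K/2}+o(1).\]
The remaining vertices of $V$, which include $b$, belong to $Y_K$. By (A4), they are all within distance $2\rho$ of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
We begin with the upper bounds. Let $n$ be large, and put $D:=\lceil(d+4)r_n\rceil$. Summing (\ref{rev}) over pairs of times and over the possible displacements shows that $(X_m)_{m\leq n}$ fails to be $D$-ascending with quenched probability at most $C_\beta n^{d+2}\beta^{-D}\leq C_\beta n^{-2}$. Let $Z$ be the greatest distance from the origin that is reached by an open $D$-ascending path from $0$. By Lemma \ref{transfer} and Proposition \ref{ascend}, for every integer $A\geq1$,
\[\bP(Z\geq AD)\leq CA^a\left(Ce^{-cA}\right)^{1/2}\leq Ce^{-cA}.\]
Since $M_n\leq n$, it follows that
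\begin{equation}\label{upper}
\limsup_{n\to\infty}\mathbb{P}(M_n\geq Ar_n)\leq Ce^{-cA},\qquad\limsup_{n\to\infty}r_n^{-2}\,\mathbb{E}M_n^2\leq C,
\end{equation}
with constants independent of $\beta$.

Now let $n':=\lfloor n^{1+\eta}\rfloor$, and let $\mathcal{E}_n$ be the event that $\mathcal{A}_n$ holds and
\[X_n\in Y_K,\qquad X_n^{(1)}>\eta r_n-K,\qquad|X_{n'}-X_n|\leq4\delta r_n.\]
If $\tau\leq n$ and $M_n<R$, then $X_\tau\in\mathcal{S}\setminus\partial B_R$. Apply Lemma \ref{walk}(i), the strong Markov property at $\tau$, and Lemma \ref{walk}(ii) with $m=n-\tau$ and $m=n'-\tau$. Together with Lemma \ref{good} and (\ref{upper}), this yields
\[\limsup_{n\to\infty}\mathbb{P}(\mathcal{E}_n^c)\leq Ce^{-cA}+C\delta^{d/2-a}+C_{A,\delta}\,\eta^{1/2}+C_{A,\delta,\beta}\,K^{-1/2}.\]
As $a<d/2$, the right-hand side can be made arbitrarily small by choosing first $A$ large, then $\delta$ small, and then any sufficiently small $\eta$ and sufficiently large $K$. Only the choice of $K$ depends on $\beta$.

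This proves the last claim of (a), and also (c), for which we take $4\delta\leq\varepsilon\log\beta$. On $\mathcal{A}_n$ we have $|Y_K|\leq K\beta^{K/2}$. So (b) holds with $S_n$ taken to be a set of $\lceil K\beta^{K/2}\rceil$ most likely values of $X_n$ under $\bP_0^\G$.

Finally, we have shown that $\liminf_n\mathbb{P}(X_n^{(1)}\geq cr_n)\geq1/2$ for some $c>0$ independent of $\beta$, and that $\mathbb{P}(X_n^{(1)}<0)\to0$. By (\ref{upper}) and the Cauchy--Schwarz inequality, the negative part of $X_n^{(1)}$ has expectation $o(r_n)$. The lower bound on $\mathbb{E}X_n^{(1)}$ follows, and this completes the proof of (a).
\end{proof}

\end{document}
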